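\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{corr}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\bb}{\overline{\mathbb{B}}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\demi}{\tfrac12}
\newcommand{\ndemi}{\tfrac n2}
\newcommand{\push}{{\pi_0}_*}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pp}{pp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}

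\title[Resonances for geometrically finite manifolds]{Classical and quantum resonances for geometrically finite hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every geometrically finite hyperbolic manifold, with cusps of any rank, we continue the resolvent of the geodesic flow meromorphically to $\cc$. We identify its first band of resonant states, Jordan blocks included, in terms of the resolvent of the Laplacian at all parameters but the non-positive integers. For non-elementary surfaces with cusps we treat these integers too and obtain the whole Ruelle spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Selberg's trace formula ties the Laplace spectrum of a compact hyperbolic surface to its closed geodesics. Behind it lies a relation between eigenfunctions: resonant states of the geodesic flow that are constant on unstable horospheres push forward to eigenfunctions of the Laplacian. After the work of Flaminio and Forni \cite{FlFo}, this was shown for compact hyperbolic manifolds by Dyatlov, Faure and Guillarmou \cite{DFG}. Guillarmou, Hilgert and Weich \cite{GHW} settled compact and convex co-compact surfaces at every value of the spectral parameter. Hadfield \cite{Ha} treated convex co-compact manifolds of higher dimension outside a half-line of half-integers, and compact rank one spaces are covered by \cite{GHW2,ArHi}.

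All these results need a compact trapped set. When there are cusps, the very existence of a Ruelle spectrum is an issue. It was proved in finite volume by Guedes Bonthonneau and Weich \cite{GBWe}. For infinite volume with cusps, the results we know of concern a strip near the leading resonance, see \cite{LiPa} and the account in \cite{KKS}. In this article we construct the Ruelle spectrum and prove the correspondence for all geometrically finite manifolds.

Let $M=\Gamma\backslash\hh^{n+1}$, $n\geq1$, where $\Gamma\subset G={\rm SO}_0(1,n+1)$ is discrete, torsion-free and geometrically finite. Let $X$ generate the geodesic flow $\varphi_t$ on the unit tangent bundle $SM$. For $\re\la>0$ set
\[
R_X(\la)f=(-X-\la)^{-1}f=-\int_0^\infty e^{-\la t}f\circ\varphi_{-t}\,dt .
\]

\begin{theo}\label{th:cont}
The family $R_X(\la):C_c^\infty(SM)\to\mc D'(SM)$ continues meromorphically to $\cc$, with polar parts of finite rank.
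\end{theo}

The poles are the \emph{Ruelle resonances}. The range $\Res_X(\la_0)$ of $\Pi_{\la_0}:=-\res_{\la_0}R_X$ is the space of \emph{generalized resonant states}, and the \emph{resonant states} are its elements killed by $X+\la_0$. The \emph{first band} $\Res^0_X(\la_0)\subset\Res_X(\la_0)$ consists of the elements killed by all vector fields tangent to the unstable bundle.

On the quantum side, let $\Delta$ be the non-negative Laplacian of $M$. By Guillarmou and Mazzeo \cite[Theorem 1.1]{GuMa}, the resolvent $R_\Delta(s)=(\Delta-s(n-s))^{-1}:C_c^\infty(M)\to C^\infty(M)$ continues meromorphically to $\cc$ with poles of finite rank. We write $\Res_\Delta(s_0)$ for the range of its residue at $s_0$. A \emph{test family} is a germ at $s_0$ of a holomorphic family $g(s)\in C_c^\infty(M)$ with fixed compact support. Finally, $\push:\mc D'(SM)\to\mc D'(M)$ is integration in the fibers, and $\nn=\{1,2,\dots\}$, $\nn_0=\nn\cup\{0\}$. Our main result is the following.

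\begin{theo}\label{th:main}
Let $M$ be a geometrically finite hyperbolic manifold of dimension $n+1$, let $\la_0\in\cc$, and assume that $s_0:=\la_0+n\notin-\nn_0$.\\
1) If $s_0\notin\ndemi-\nn_0$, then
\[
\push:\Res_X^0(\la_0)\to\Res_\Delta(s_0)
\]
is an isomorphism. It intertwines $X(n-X)$ with $\Delta$, so the Jordan blocks of $X$ and $\Delta$ on these spaces have the same sizes.\\
2) If $s_0=\ndemi$, then $u\mapsto\push(X+s-n)^{-1}u$ is an isomorphism from $\Res_X^0(\la_0)$ onto the space of polar parts at $s_0$ of the families $R_\Delta(s)g(s)$, where $g$ is a test family.\\
3) If $s_0\in\ndemi-\nn$, then $\push$ is an isomorphism from $\Res_X^0(\la_0)$ onto the space of functions
\[
\res_{s=s_0}\frac{R_\Delta(s)g(s)-v}{s-s_0},
\]
where $g$ is a test family and $v\in L^2(M)$ solves $(\Delta-s_0(n-s_0))v=g(s_0)$.
\end{theo}

For surfaces the remaining points can be described as well. Surfaces without cusps are treated in \cite{GHW}, so let $n=1$ and suppose that $M$ has $n_c\geq1$ cusps. Let $E_j(s)$, $1\leq j\leq n_c$, be the Eisenstein series of the cusps. View $\Gamma$ as a subgroup of ${\rm PSL}_2(\rr)$ with limit set $\Lambda\subset\rr\cup\{\infty\}$. For $\ell\in\nn$, let $H_\ell(M)$ be the space of $\Gamma$-invariant holomorphic differentials $F(z)dz^\ell$ on $\overline\cc\setminus\Lambda$ with the following property: whenever a parabolic fixed point is moved to $\infty$ by an element of ${\rm PSL}_2(\rr)$, the limits $F(\pm i\infty)$ are finite and
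\begin{equation}\label{match}
F(i\infty)+F(-i\infty)=0 .
\end{equation}

\begin{theo}\label{th:surf}
Let $M$ be a non-elementary geometrically finite hyperbolic surface with $n_c\geq1$ cusps.\\
1) Let $\la_0=-\demi-k$ with $k\in\nn$. Then $\push$ maps the resonant states in $\Res^0_X(\la_0)$ isomorphically onto the span of the $E_j(k+\demi)$, and
\[
\dim\Res^0_X(\la_0)=n_c+\dim\Res_\Delta(\demi-k).
\]
2) Let $\la_0=-\ell$ with $\ell\in\nn$. There is an exact sequence
\[
0\longrightarrow H_\ell(M)\longrightarrow\Res^0_X(-\ell)\xrightarrow{\ \push\ }\Res_\Delta(1-\ell)\longrightarrow0 .
\]
The image of $H_\ell(M)$ is the space of resonant states in $\Res^0_X(-\ell)$, and $F$ is read off from their Fourier modes of order $\pm\ell$ in the fibers. We have $\dim H_\ell(M)=(2\ell-1)|\chi(M)|$, except when $\ell=1$ and $M$ has finite area, in which case the dimension is $|\chi(M)|+1$.
\end{theo}

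In contrast with the convex co-compact case, the points $-\demi-k$ are thus always first band resonances. The other bands are generated by the stable horocyclic field $U_+$, as in \cite{GHW}.

\begin{prop}\label{bands}
For a geometrically finite hyperbolic surface,
\[
\Res_X(\la_0)=\bigoplus_{j\geq0}U_+^j\Res^0_X(\la_0+j),
\]
and $U_+^j$ is injective on $\Res^0_X(\la_0+j)$ if $\la_0+j\neq0$.
\end{prop}

Two questions are left open when $n\geq2$. We do not describe the first band at $s_0\in-\nn_0$. Nor do we identify the higher bands with resonant states on symmetric tensors, as \cite{DFG,Ha} do in the absence of cusps.

We now outline the proofs. The Laplace transform of a correlation function is a series $\sum_\gamma|\gamma|^{-s}\phi(\gamma/|\gamma|)$, where $\phi$ is a smooth function on matrices. We continue all such series by means of a transfer operator built from a partition of unity on the limit set. At parabolic points we subtract Taylor polynomials, as Mayer did for the Gauss map \cite{Ma}, and the spectral estimate is that of Ruelle for expanding maps \cite{Ru}. A related continuation, for averages over $\Gamma$ of sections on the sphere at infinity, was obtained by Bunke and Olbrich \cite{BuOl} through scattering theory.

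The proofs in \cite{DFG,GHW,Ha} characterize resonant states by supports, wave front sets and asymptotics, which we do not attempt at cusps of intermediate rank. Instead we expand $\push R_X(\la)\pi_0^*$ in the operators $R_\Delta(s+2j)$, as one does for Poincar\'e series \cite{GuMa}, and isolate the first band by its infinitesimal character. A duality argument then shows that only the injectivity of the Poisson transform is needed. At integer points on surfaces we use the Cauchy transform of \cite{GHW} and a regularity condition at the cusps in the spirit of \cite{BuOl}.

\section{Geodesic flow on hyperbolic manifolds}

\subsection{Hyperbolic space}
Let $V=\rr^{n+2}$ carry the form $(x|x')=x_0x_0'-x_1x'_1-\dots-x_{n+1}x'_{n+1}$. Let $\hh=\hh^{n+1}$ be the upper sheet of $\{(x|x)=1\}$, let $o=(1,0)$, and let $\mc C$ be the future light cone without its vertex. The map $x\mapsto(x_1,\dots,x_{n+1})/x_0$ identifies $\hh$ with the interior of the closed unit ball $\bb$, on which $G$ acts projectively. Setting $a_\pm=x\pm v$ for $(x,v)\in S\hh$, we get
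\[
S\hh=\{(a_+,a_-)\in\mc C\times\mc C;\ (a_+|a_-)=2\},\qquad \varphi_t(a_+,a_-)=(e^ta_+,e^{-t}a_-).
\]
The unstable leaves are the level sets of $a_-$. The Liouville measure is $\delta(\demi(a_+|a_-)-1)\,da_+da_-$, where $da$ is a suitably normalized invariant measure on $\mc C$, homogeneous of degree $n$. All pairings $\cjg\cdot,\cdot\cjd$ below are bilinear.

We have $M=\Gamma\backslash G/K$ and $SM=\Gamma\backslash G/K_0$ with $K={\rm SO}(n+1)$ and $K_0={\rm SO}(n)$. The stable and unstable directions are spanned by two commuting families of left invariant fields $U_i^+$ and $U_i^-$, $1\leq i\leq n$. They can be normalized so that
\begin{equation}\label{lie}
[X,U_i^\pm]=\pm U_i^\pm,\qquad U_i^+-U_i^-\in{\rm Lie}(K),\qquad \Omega=X^2-nX+\sum_iU_i^+U_i^- ,
\end{equation}
where the last formula gives the Casimir operator on $K_0$-invariant functions; see \cite[Section 3]{DFG}. On $K$-invariant functions, $\Omega=-\Delta$ and the center $\mc Z$ of the enveloping algebra acts by polynomials in $\Delta$. Up to a constant, $\push$ is the average over $K$, so it commutes with $\mc Z$.

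\subsection{Poisson--Helgason transform}
Write $a_-=\Phi\cdot(1,\xi)$, where $\xi\in\mathbb S^n$ is the backward endpoint. A distribution $u$ on $S\hh$ killed by the $U_i^-$ and by $X+\la$ depends only on $a_-$ and is homogeneous of degree $\la$. Hence, with $s=\la+n$,
\begin{equation}\label{poisson}
u=\Phi^\la\,\omega(\xi),\quad\omega\in\mc D'(\mathbb S^n),\qquad\push u(x)=\cjg\omega,(x|(1,\xi))^{-s}\cjd .
\end{equation}
The following is a special case of a theorem of Helgason.

\begin{lemm}\label{helgason}
If $s\notin-\nn_0$ and $\push u=0$, then $u=0$.
\end{lemm}
\begin{proof}
All coefficients of the binomial series of $(1-z\cdot\xi)^{-s}$ are non-zero. Expanding at $z=0$, we see that $\omega$ annihilates all polynomials in $\xi$.
\end{proof}

\subsection{Geometrically finite quotients}\label{sec:gf}
We use the following facts from \cite{Bow}, see also \cite[Section 2]{GuMa}. Each point of the limit set $\Lambda$ is conical or is a parabolic fixed point. That $\xi$ is conical means that infinitely many points of $\Gamma o$ lie within a bounded distance of the ray from $o$ to $\xi$.

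Let $p$ be a parabolic fixed point, placed at infinity in the half-space model. Its stabilizer $\Gamma_p$ preserves an affine subspace $\rr^k$ of the boundary. It has a subgroup $\{\gamma_m\}_{m\in L}$ of finite index, which translates $\rr^k$ by a lattice $L$ and rotates the orthogonal directions. For large $R$, the set of points at Euclidean distance at least $R$ from $\rr^k$ is disjoint from its images under $\Gamma\setminus\Gamma_p$.

This set therefore meets $\Gamma o$ in at most one $\Gamma_p$-orbit, and not at all once $R$ is increased. Since the $\gamma_m$ act co-compactly on the closure of its complement, we can choose
\begin{equation}\label{psi}
\psi\in C_c^\infty(\bb\setminus\{p\}),\quad\psi\geq0,\qquad\sum_{m\in L}\psi\circ\gamma_m^{-1}=1\ \textrm{ on }\Gamma o .
\end{equation}
Put $\hat p=(1,p)$. Translation by $m$ is the exponential of $N_m:x\mapsto(x|\hat p)m-(x|m)\hat p$, and the rotation part $A_m$ fixes $\hat p$ and $m$. Thus, as matrices,
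\begin{equation}\label{gammam}
\gamma_m=|m|^2Q+N_m+A_m,\qquad Qx=\demi(x|\hat p)\hat p .
\end{equation}
As $m\mapsto A_m$ is a bounded representation of $L$, its entries are linear combinations of unitary characters.

\section{Ruelle resonances for geometrically finite quotients}

\subsection{Orbital series}
Let $\mc Y$ be the set of matrices
\[
Y(z,\zeta,Z)=\begin{pmatrix}1&\zeta^t\\ z&z\zeta^t+Z\end{pmatrix},\qquad z\in\bb,\quad\zeta\in\rr^{n+1},\quad Z\in{\rm Mat}_{n+1}(\rr).
\]
For $g\in G$ set $|g|=g_{00}=\cosh d(o,go)$ and $[g]=g/|g|\in\mc Y$. Let $w_g(z)>0$ be the zeroth coordinate of $g(1,z)$. Multiplying out gives
\begin{equation}\label{action}
g\,Y(z,\zeta,Z)=w_g(z)\,Y\big(g(z),\ \zeta+Z^t\nabla\log w_g(z),\ Dg(z)Z\big).
\end{equation}
The Cartan decomposition reduces the following statements to the case of a boost, where they are immediate. The coordinates of $[g]$ satisfy $z=go$, $|\zeta|<1$ and $\|Z\|\leq|g|^{-1}$. Moreover,
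\begin{equation}\label{deriv}
\|Dg(z)\|\leq C|g|\,w_g(z)^{-2},\qquad z\in\bb .
\end{equation}

Fix $r\in\nn$, and let $\mc E$ be the Fr\'echet space of smooth functions of $(\zeta,Z)$ with values in $C^r(\bb)$. For $\phi\in\mc E$ set
\[
\tau_s(g)\phi(Y)=w_g(z)^{-s}\phi\big(gY/w_g(z)\big),\qquad\Sigma_s\phi=\sum_{\gamma\in\Gamma}|\gamma|^{-s}\phi([\gamma]).
\]
The series converges for $\re s>n$, and there $\Sigma_s\tau_s(\gamma)=\Sigma_s$ for $\gamma\in\Gamma$. For a parabolic fixed point $p$, let $J_p\phi$ be the Taylor polynomial of $\phi$ in $z$ at $p$, of degree $r-1$.

\begin{lemm}\label{cusp}
The operator $S_p(s)=\psi\sum_{m\in L}\tau_s(\gamma_m)$ on $\mc E$ continues meromorphically to $\re s>(n-r)/2$. At each pole, the polar coefficients of $S_p(s)\phi$ depend only on finitely many of the functions $\pl_z^\alpha\pl_Z^\beta\phi(p,\cdot,0)$, $|\alpha|<r$. Moreover,
\begin{equation}\label{tail}
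\psi\,\tau_s(\gamma_m)(1-J_p)=O(|m|^{-2\re s-r})\quad\textrm{as operators on }\mc E.
\end{equation}
\end{lemm}
\begin{proof}
On $\supp\psi$ the entry $(QY)_{00}=\demi(1-z\cdot p)$ is bounded below. By \eqref{gammam}, we have there, with all derivatives in $z$,
\begin{equation}\label{est}
|m|^{-2}w_{\gamma_m}(z)=\demi(1-z\cdot p)+O(|m|^{-1}),\qquad\gamma_m(z)=p+O(|m|^{-1}).
\end{equation}
For $|\alpha|\leq r$, the function $\pl_z^\alpha(1-J_p)\phi$ and its derivatives in $(\zeta,Z)$ are $O(|z-p|^{r-|\alpha|})$. Now \eqref{action}, \eqref{est} and the chain rule give \eqref{tail}. This bound is summable for $\re s>(n-r)/2$.

The function $\Psi_s(Y)=Y_{00}^{-s}(J_p\phi)(Y/Y_{00})$ is smooth on all matrices with $Y_{00}>0$, and for $m\neq0$
\[
\tau_s(\gamma_m)J_p\phi(Y)=|m|^{-2s}\,\Psi_s\big(QY+|m|^{-2}(N_m+A_m)Y\big).
\]
Expand $\Psi_s$ at $QY$ to order $r-1$. The remainder is again $O(|m|^{-2\re s-r})$. The other terms are finite sums of products of a derivative of $\Psi_s$ at $QY$, a polynomial in $Y$, and a factor $q(m)\theta(m)|m|^{-2s-2j}$, with $q$ a polynomial and $\theta$ a unitary character of $L$. Summing these factors over $m\neq0$ gives Epstein zeta functions, which are meromorphic on $\cc$ by Poisson summation \cite{Ep}. Finally, the matrix $QY/(QY)_{00}$ has coordinates of the form $(p,\cdot,0)$, which gives the claim on polar coefficients.
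\end{proof}

\subsection{The transfer operator}
Say that $\gamma$ \emph{contracts} at $z$ if $w_\gamma(z)>2$ and $\|D\gamma(z)\|<\demi$. Let $\xi$ be conical and let $\gamma o$ stay near the ray from $o$ to $\xi$. Then
\[
w_\gamma(\gamma^{-1}\xi)=(\gamma o|(1,\xi))^{-1}\geq c|\gamma| .
\]
By \eqref{deriv}, there are $\gamma\in\Gamma$ and a neighborhood $O$ of $\xi$ in $\bb$ such that $\gamma$ contracts on $\gamma^{-1}O$. If $p$ is parabolic, then by \eqref{est} all but finitely many $\gamma_m$ contract on $\supp\psi$. Choose a neighborhood $O$ of $p$ that avoids $\gamma_m(\supp\psi)$ for the exceptional $m$.

Cover $\Lambda$ by finitely many of these neighborhoods $O_i$, with associated elements $\gamma_i$ or parabolic points $p_i$. Take a smooth partition of unity $\chi_0+\sum_i\chi_i=1$ on $\bb$, with $\supp\chi_i\subset O_i$ and $\chi_0=0$ near $\Lambda$. Define
\[
T(s)=\sum_{i\textrm{ conical}}\tau_s(\gamma_i)\chi_i+\sum_{i\textrm{ parabolic}}S_{p_i}(s)\chi_i .
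\]
This is a countable sum of \emph{branches} $c(z)\tau_s(\gamma)$, where $\gamma$ contracts on $\supp c$. The invariance of $\Sigma_s$ and \eqref{psi} give $\Sigma_sS_p(s)=\Sigma_s$. Hence
\begin{equation}\label{renewal}
\Sigma_s(1-T(s))\phi=\Sigma_s(\chi_0\phi),\qquad\re s>n .
\end{equation}
The right-hand side is a finite sum.

The branches do not contract the variable $\zeta$, so we work modulo high powers of $Z$. Fix $N\in\nn$. Let $\mc J$ be the Banach space of $C^r$ functions of $z$ with values in the polynomials in $Z$ of degree less than $N$. Let $j:\mc E\to C^\infty(\rr^{n+1}_\zeta;\mc J)\subset\mc E$ take the Taylor polynomial at $Z=0$. By \eqref{action} and Taylor's formula in $\zeta$,
\begin{equation}\label{jets}
jT(s)=\sum_{|\alpha|<N}T_\alpha(s)\pl_\zeta^\alpha j,\qquad T_\alpha(s)h:=jT(s)\big(\zeta^\alpha h/\alpha!\big)\big|_{\zeta=0}\quad(h\in\mc J).
\end{equation}
The operator $T_0$ preserves the degree in $Z$, and $T_\alpha$ raises it by $|\alpha|$. If $r\geq2N$, Lemma \ref{cusp} shows that the $T_\alpha(s)$ are meromorphic families of bounded operators on $\mc J$ for $\re s>n-N$, with poles of finite rank.

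\begin{lemm}\label{fredholm}
If $r$ is large enough, $(1-T_0(s))^{-1}$ is meromorphic on $\mc J$ for $\re s>n-N$, with poles of finite rank.
\end{lemm}
\begin{proof}
Norm the polynomials by their supremum over $\|Z\|\leq1$, and let $\|h\|=\|D^rh\|_\infty+\|h\|_{C^{r-1}}$. A branch $b$ acts by $L_bh=c\,w_\gamma^{-s}h(\gamma(z),D\gamma(z)Z)$. Therefore
\[
\|L_bh\|\leq\mu_b\|h\|+C_{b,s}\|h\|_{C^{r-1}},\qquad\mu_b=\sup_z|c|\,w_\gamma^N\|D\gamma\|^r .
\]
By contraction, \eqref{est} and dominated convergence, $\sum_b\mu_b\to0$ as $r\to\infty$. Take $r\geq2N$ with $\sum_b\mu_b\leq\demi$.

Each $J_p$ has finite rank on $\mc J$. By \eqref{tail}, locally in $s$ and modulo a meromorphic family of finite rank, $T_0(s)$ is thus a finite sum of branches plus a holomorphic family of norm at most $\frac14$. Call this sum $T'$. Then $\|T'h\|\leq\frac34\|h\|+C\|h\|_{C^{r-1}}$. Since $C^r\subset C^{r-1}$ is compact, $1-tT'$ is semi-Fredholm for all $t\in[0,1]$, hence Fredholm of index $0$.

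For real $s\to+\infty$, \eqref{est} gives $\|T_0(s)\|\leq Cs^r\sum_b\sup_{\supp c}w_\gamma^{-s}\to0$. The meromorphic Fredholm theorem of Gohberg and Sigal \cite{GoSi} now applies.
\end{proof}

\begin{prop}\label{orbital}
With $r$ as in Lemma \ref{fredholm}, the functional $\Sigma_s$ on $\mc E$ continues meromorphically to $\re s>n-N$. For each $s_0$ in this half-plane there is a closed subspace $\mc J'\subset\mc J$ of finite codimension such that $\Sigma_s\phi$ is holomorphic at $s_0$ whenever $j\phi$ takes its values in $\mc J'$.
\end{prop}
\begin{proof}
The operator $(1-T_0)^{-1}\sum_{\alpha\neq0}T_\alpha\pl^\alpha_\zeta$ raises the degree in $Z$, so it is nilpotent. Hence $1-\sum_\alpha T_\alpha(s)\pl_\zeta^\alpha$ is inverted by a finite sum $H(s)=\sum_\alpha H_\alpha(s)\pl_\zeta^\alpha$, where the $H_\alpha(s)$ are meromorphic on $\mc J$ with poles of finite rank. Put $h_s=H(s)j\phi$. By \eqref{renewal},
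\[
\Sigma_s\phi=\Sigma_s(\chi_0h_s)+\Sigma_s\big(\phi-(1-T(s))h_s\big).
\]
By \eqref{jets}, the argument of the last term is a meromorphic family in $\ker j$. Elements of $\ker j$ are $O(|\gamma|^{-N})$ at $[\gamma]$, so $\Sigma_s$ converges on $\ker j$ for $\re s>n-N$. This gives the continuation.

Let $\mc J'$ be the set of $h$ satisfying two conditions. First, each $H_\alpha(s)h$ is holomorphic at $s_0$. Second, the $z$-derivatives of order less than $r$ of $H_\alpha(s)h$ at the points $p_i$ vanish at $s_0$, to at least the order of the pole of $S_{p_i}$. These are finitely many continuous linear conditions. If $j\phi$ takes its values in $\mc J'$, then $h_s$ is holomorphic at $s_0$, and so is $T(s)h_s$ by Lemma \ref{cusp}.
\end{proof}

\subsection{Continuation of the resolvent}
\begin{proof}[Proof of Theorem \ref{th:cont}]
Every element of $C_c^\infty(SM)$ is the $\Gamma$-average $\bar f$ of some $f\in C_c^\infty(S\hh)$. For $\re\la>0$ and $s=\la+n$ we have $\cjg R_X(\la)\bar f_1,\bar f_2\cjd=-\sum_\gamma F_s(\gamma)$, where
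\[
F_s(\gamma)=\int_0^\infty e^{-\la t}\int_{S\hh}f_1(\varphi_{-t}y)f_2(\gamma^{-1}y)\,dy\,dt .
\]
Each $F_s(\gamma)$ is entire, since $|t-d(o,\gamma o)|\leq C$ on the support of the integrand. Substituting $y=(\gamma b,e^{-t}a)$ and integrating in $t$ gives
\[
F_s(\gamma)=\int_{q>1}q^{-s}f_1(\gamma b/q,a)f_2(b,\gamma^{-1}a/q)\,da\,db,\qquad q=\demi(\gamma b|a),
\]
and $q=e^t\geq c|\gamma|$ on the support.

Using a tubular neighborhood, fix a continuous linear extension operator from $C_c^\infty(S\hh)$ to $C_c^\infty(\{(a_+|a_-)>1\})\subset C_c^\infty(V\times V)$. Let $Y^\dagger$ be the adjoint for $(\cdot|\cdot)$, so that $\gamma^\dagger=\gamma^{-1}$. Take $\kappa\in C^\infty(\rr)$ equal to $0$ near $(-\infty,0]$ and to $1$ on $[c/2,\infty)$, and set
\begin{equation}\label{phis}
\phi_s(Y)=\int_{\mc C\times\mc C}\kappa(q)q^{-s}f_1(Yb/q,a)f_2(b,Y^\dagger a/q)\,da\,db,\qquad q=\demi(Yb|a).
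\end{equation}
This is an entire family in $C^\infty(\mc Y)$, continuous in $(f_1,f_2)$ for fixed supports. For all but finitely many $\gamma$ we have $F_s(\gamma)=|\gamma|^{-s}\phi_s([\gamma])$. So $\cjg R_X(\la)\bar f_1,\bar f_2\cjd+\Sigma_s\phi_s$ is entire. As $N$ is arbitrary, Proposition \ref{orbital} gives the continuation.

It remains to bound the rank. Put $x=(1,z)$ and $x'=(1,-\zeta)$. At $Z=0$,
\[
q=\demi(x|a)(x'|b),\qquad Yb/q=\frac{2x}{(x|a)},\qquad Y^\dagger a/q=\frac{2x'}{(x'|b)} .
\]
Since $(x|a)\geq0$ and the $f_i$ have compact support, both $(x|a)$ and $(x'|b)$ are bounded below on the support of the integrand. After decreasing $c$, we may therefore compute the derivatives of $\phi_s$ at $Z=0$ by dropping $\kappa$ and integrating over $\{(x|a)>0\}\times\{(x'|b)>0\}$.

Differentiation in $Z$ and $s$ produces derivatives of the $f_i$, multiplied by polynomials in $a$, $b$, $x$, $x'$ and in the inverses and logarithms of $(x|a)$ and $(x'|b)$. Hence the variables separate:
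\[
\pl_s^i\pl_Z^\beta\phi_s\big|_{s=s_0,\,Z=0}=\sum_l(\mc A_{i\beta l}f_1)(z)\,(\mc A'_{i\beta l}f_2)(\zeta).
\]
The sum is finite, and the linear maps $\mc A_{i\beta l}:C_c^\infty(S\hh)\to C^\infty(\bb)$ depend neither on $f_2$ nor on $\kappa$. Suppose that $Z^\beta\mc A_{i\beta l}f_1\in\mc J'$ for all $l$, all $|\beta|<N$, and all $i$ less than the order of the pole of $\Sigma_s$. Then $\Sigma_s\phi_s$ is holomorphic at $s_0$ for every $f_2$. These are finitely many linear conditions on $f_1$, so the polar part has finite rank.
\end{proof}

\begin{rem}\label{rough}
The second argument of $f_1$ in \eqref{phis} is a variable of integration. The continuation therefore extends continuously to $f_1=f(a_+,a_-)\nu(a_-)$ with $f\in C_c^\infty(S\hh)$ and $\nu\in\mc D'(\mc C)$. By approximating $\nu$ with smooth functions, we see that the polar coefficients of $R_X(\la)\bar f_1$ at $\la_0$ still lie in the finite dimensional space $\Res_X(\la_0)$.
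\end{rem}

\section{Quantum resonances and the first band}

Throughout this section, $s=\la+n$, $\eps=s-s_0$ and $\mu=s_0(n-s_0)$. We write $\pp$ for the polar part at $\eps=0$, and $\equiv$ for equality of polar parts. The operator $\Pi=\Pi_{\la_0}$ commutes with $X$. Comparing Laurent coefficients in $(-X-\la)R_X(\la)=1$ shows that $X+\la_0$ is nilpotent on $\Res_X(\la_0)$ and that
\begin{equation}\label{ppR}
\pp R_X(\la)=-(X+\la)^{-1}\Pi .
\end{equation}
For $u\in\Res_X(\la_0)$ we set
\[
\PP u(s)=\push(X+\la)^{-1}u=\sum_{j\geq0}\eps^{-j-1}\push(-X-\la_0)^ju .
\]

\subsection{Infinitesimal characters}
For $\re\la>0$, the integral defining $R_X(\la)$ makes sense on $\Gamma\backslash G$ and commutes with $\mc Z$. If $U$ is a product of $j$ fields $U_i^-$, then by \eqref{lie}
\begin{equation}\label{shift}
UR_X(\la)=R_X(\la+j)U .
\end{equation}
So $U$ kills $\Res_X(\la_0)$ when $j>-\re\la_0$. Also, the $K_0$-invariant operator $\Delta_-=\sum_i(U_i^-)^2$ maps $\Res_X(\la_0)$ into $\Res_X(\la_0+2)$.

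Let $\vartheta$ be the character by which $\mc Z$ acts on $K$-invariant solutions of $(\Delta-\mu)f=0$. Let $\mc B\subset\Res_X(\la_0)$ be the generalized eigenspace of $\mc Z$ for $\vartheta$. Choose $\mathsf E\in\mc Z$ acting on $\Res_X(\la_0)$ as the spectral projector onto $\mc B$.

We use the following form of the Harish-Chandra homomorphism \cite[Chapter V]{Kn}. Let $v$ be killed by the $U_i^-$ and by a power of $X+\la$, and let it transform under $K_0$ like the spherical harmonics of degree $m$. Then $v$ is a sum of generalized eigenvectors of $\mc Z$ whose parameters are, up to permutations and signs,
\begin{equation}\label{HC}
(\la+\ndemi,\ m+\ndemi-1,\ \ndemi-2,\ \ndemi-3,\dots).
\end{equation}
There are $\lfloor n/2\rfloor+1$ entries. For $\la=\la_0$ and $m=0$ the character is $\vartheta$. In particular $\Res^0_X(\la_0)\subset\mc B$.

\begin{lemm}\label{link}
Let $s_0\notin-\nn_0$ and $u\in\mc B\setminus\Res^0_X(\la_0)$. Then $s_0=\ndemi-k$ for some $k\in\nn$, and $\Delta_-^ku$ is a non-zero element of $\Res^0_X(\la_0+2k)$.
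\end{lemm}
\begin{proof}
Let $j\geq1$ be maximal such that the span $W$ of the vectors $U^-_{i_1}\cdots U^-_{i_j}u$ is non-zero. Then $W$ is killed by the $U_i^-$ and by a power of $X+\la_0+j$, and $\mc Z$ has generalized character $\vartheta$ on it. As a $K_0$-module, $W$ is a quotient of ${\rm Sym}^j\cc^n$. Its constituents are therefore spherical harmonics of degrees $m\equiv j\bmod2$.

If $n=1$, \eqref{HC} gives $2s_0+j=1$, and $j$ is even because $s_0\notin-\nn_0$. If $n\geq2$, it gives the equality of unordered pairs
\[
\{(s_0+j-\ndemi)^2,\,(m+\ndemi-1)^2\}=\{(s_0-\ndemi)^2,\,(\ndemi-1)^2\}.
\]
Suppose $m\geq1$. Then $s_0-\ndemi=\pm(m+\ndemi-1)$ and $|s_0+j-\ndemi|=\ndemi-1$. The plus sign contradicts $j\geq1$, and the minus sign gives $s_0=1-m\in-\nn_0$. So only $m=0$ occurs, $j=2k$ is even, and $2s_0+j=n$. In all cases $W$ is spanned by $\Delta_-^ku$.
\end{proof}

\begin{lemm}\label{inj}
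Let $s_0\notin-\nn_0$. Then $\PP$ is injective on $\mc B$, and $u\in\mc B$ lies in $\Res^0_X(\la_0)$ if and only if $(\Delta-s(n-s))\PP u\equiv0$.
\end{lemm}
\begin{proof}
The kernel of $\PP$ in $\Res^0_X(\la_0)$ is $X$-invariant. By Lemma \ref{helgason} it contains no eigenvector, so it is zero. The same holds at $\la_0+2k$ for $k\in\nn$.

The map $\push$ kills the range of $U_i^+-U_i^-$. So \eqref{lie} gives $\push\Omega=\push(X^2-nX+\Delta_-)$ on $\mc D'(SM)$. Since $\la^2+n\la-X^2+nX$ is divisible by $X+\la$, it follows that for any $u\in\Res_X(\la_0)$
\begin{equation}\label{key}
(\Delta-s(n-s))\PP u(s)\equiv-\push\Delta_-(X+\la)^{-1}u=-(\PP\Delta_-u)(s+2).
\end{equation}
This vanishes if $u$ is in the first band. Conversely, if it vanishes, then $\PP\Delta_-u=0$. Applying \eqref{key} repeatedly, we get $\PP\Delta_-^ku=0$ for all $k\geq1$. If $u\in\mc B$, Lemma \ref{link} and the first paragraph force $u\in\Res^0_X(\la_0)$. In particular, $\PP u=0$ implies $u\in\Res_X^0(\la_0)$, and then $u=0$.
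\end{proof}

\subsection{Duality}
Let $\iota$ be the pull-back by $(x,v)\mapsto(x,-v)$. It is the right translation by an element of $K$, so it commutes with $\mc Z$. It also satisfies $\iota X=-X\iota$, and hence the transpose of $\Pi$ is $\iota\Pi\iota$. The next lemma holds for every $\la_0$.

\begin{lemm}\label{dual}
Let $\mc T\subset C_c^\infty(SM)$ be a $\iota$-invariant subspace. Suppose that $u=0$ is the only element of $\mc B$ such that all $X^ju$ annihilate $\mc T$. Then $\PP\mc B$ is obtained as follows: take the polar parts of $\push R_X(\la)f(s)$, where $f$ is a polynomial with coefficients in $\mc T$, and project them onto the generalized $\mu$-eigenspace of $\Delta$.
\end{lemm}
\begin{proof}
We claim that $\mc B=\cc[X]\mathsf E\Pi\mc T$. Let $f\in C_c^\infty(SM)$ annihilate the right-hand side, and put $u=\mathsf E^t\Pi\iota f$. Transposition preserves $\mc Z$ and $\ker\vartheta$, since polynomials in $\Delta$ are symmetric. A power of $\ker\vartheta$ kills $\mathsf E\Pi$, hence also $\mathsf E^t\Pi$, so $u\in\mc B$. For all $h\in C_c^\infty(SM)$,
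\[
\cjg X^j\mathsf E\Pi h,f\cjd=\cjg\iota h,X^ju\cjd .
\]
Taking $h\in\mc T$ gives $u=0$. Taking $h$ arbitrary then shows that $f$ annihilates $\mc B$. As $\mc B$ is finite dimensional, the claim follows.

By \eqref{ppR}, $\PP\mc B$ thus consists of the polar parts of $\push\mathsf ER_X(\la)f(s)$. Since $\mc Z$ acts on $K$-invariant functions through $\Delta$, the element $\mathsf E$ acts on $\push\Res_X(\la_0)$ as the projector onto the generalized $\mu$-eigenspace.
\end{proof}

\subsection{The correspondence}
If $s_0\notin\ndemi-\nn$, let $\mc Q(s_0)$ be the space of polar parts of $R_\Delta(s)g(s)$, where $g$ is a test family. If $s_0\in\ndemi-\nn$, let it be the space of polar parts of $\eps^{-1}(R_\Delta(s)g(s)-v)$, where in addition $v\in L^2(M)$ and $(\Delta-\mu)v=g(s_0)$.

\begin{theo}\label{precise}
If $s_0\notin-\nn_0$, then $\PP:\Res^0_X(\la_0)\to\mc Q(s_0)$ is an isomorphism.
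\end{theo}
\begin{proof}
By Lemma \ref{inj}, we may apply Lemma \ref{dual} with $\mc T=\pi_0^*C_c^\infty(M)$. We therefore study $A(s)=-\push R_X(\la)\pi_0^*$. For $\re s>n$, the kernels of $A(s)$ and $R_\Delta(s)$ are the sums over $\Gamma$ of the following functions of the distance $d$:
\[
\frac{e^{-\la d}}{\sinh^nd}=\frac{2^ne^{-sd}}{(1-e^{-2d})^n},\qquad G_s=c(s)\,e^{-sd}\,{}_2F_1(\ndemi,s;s-\ndemi+1;e^{-2d}).
\]
Here $c(s)=\Gamma(s)/(2\pi^{n/2}\Gamma(s-\ndemi+1))$. Outside $-\nn_0$, both $G_s$ and $c(s)$ are holomorphic, and $c$ vanishes only at the points $\ndemi-k$, $k\in\nn$, to first order. At such a point the first $k$ terms of the series for $G_s$ vanish, and $G_{n/2-k}=G_{n/2+k}$.

For $j\in\nn_0$ define
\[
K_j=\frac{G_{s+2j}-G_{s+2j+2k}}{c(s+2j)}\ \textrm{ if }s_0+2j=\ndemi-k,\ k\in\nn,\qquad K_j=\frac{G_{s+2j}}{c(s+2j)}\ \textrm{ otherwise}.
\]
Each $K_j$ is holomorphic at $s_0$ and equals $e^{-(s+2j)d}$ times a power series in $e^{-2d}$ with constant term $1$. There are thus meromorphic functions $b_j$, holomorphic at $s_0$ and with $b_0=2^n$, such that
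\[
\frac{e^{-\la d}}{\sinh^nd}=\sum_{j<N}b_j(s)K_j+O(e^{-(\re s+2N)d}),\qquad d\to\infty .
\]
The sum over $\Gamma$ of the remainder converges for $\re s>n-2N$. For $N$ large, analytic continuation gives
\begin{equation}\label{expansion}
A(s)\equiv\sum_{j<N}b_j(s)\mathbf K_j(s),
\end{equation}
where $\mathbf K_j$ is obtained from $K_j$ by replacing $G$ with $R_\Delta$.

By the resolvent equation, the polar part of the $j$-th term takes its values in the generalized eigenspace of $\Delta$ for $(s_0+2j)(n-s_0-2j)$. This number equals $\mu$ only if $j=0$ or $s_0=\ndemi-j$. If $s_0\notin\ndemi-\nn$, we conclude that $\PP\mc B=\mc Q(s_0)$. In that case $\mc B=\Res^0_X(\la_0)$ by Lemma \ref{link}, and we are done.

Now let $s_0=\ndemi-k$. The terms $j=0$ and $j=k$ remain. So there is a function $b$, holomorphic at $s_0$, such that $\PP\mc B$ consists of the polar parts of
\[
w_g=\eps^{-1}\big(R_\Delta(s)-R_\Delta(s+2k)\big)g(s)+b(s)R_\Delta(s+2k)g(s).
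\]
Let $P_\mu$ be the orthogonal projector onto $\ker_{L^2}(\Delta-\mu)$. The spectrum of $\Delta$ below $n^2/4$ is discrete \cite{LaPh}, so $R_\Delta(s+2k)\equiv P_\mu/(2k\eps)$. Moreover $(\Delta-s(n-s))R_\Delta(s+2k)=1-4k\eps R_\Delta(s+2k)$. Hence
\begin{equation}\label{obstruction}
(\Delta-s(n-s))w_g\equiv2\eps^{-1}P_\mu g(s_0).
\end{equation}
By Lemma \ref{inj}, $\PP\Res^0_X(\la_0)$ consists of the $\pp w_g$ with $P_\mu g(s_0)=0$. For such $g$, the family $R_\Delta(s+2k)g(s)$ is holomorphic. Its value $v$ at $s_0$ is an $L^2$ solution of $(\Delta-\mu)v=g(s_0)$, and $w_g\equiv\eps^{-1}(R_\Delta(s)g(s)-v)$. Thus $\PP\Res^0_X(\la_0)\subset\mc Q(s_0)$.

Conversely, let $(g,v)$ be as in the definition of $\mc Q(s_0)$. Then $P_\mu g(s_0)=0$, and $v$ differs from the solution just found by an element of $\Ran P_\mu$. The space $\PP\mc B$ is stable under $\Delta$ and under multiplication by $s$, modulo holomorphic terms. By \eqref{obstruction} it contains $\eps^{-1}\Ran P_\mu$, and by Lemma \ref{inj} this subspace lies in $\PP\Res^0_X(\la_0)$. This proves the reverse inclusion.
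\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Part 2) is a case of Theorem \ref{precise}. On the first band, $\Delta\push=\push X(n-X)$ by \eqref{lie}. If $s_0\neq\ndemi$, then $X$ is a polynomial in $X(n-X)$ on this space. So $\PP u$ is determined by its residue $\push u$, and 3) follows. For $s_0\neq\ndemi$, each polar coefficient of $R_\Delta$ is a polynomial in $\Delta$ times the residue, which commutes with $\Delta$. The residues of the families $R_\Delta(s)g(s)$ therefore make up exactly $\Res_\Delta(s_0)$, and 1) follows.
\end{proof}

\section{Surfaces with cusps}

Let $n=1$ and $G={\rm PSL}_2(\rr)$, and write $U_\pm=U_1^\pm$. In the first three subsections $M$ is as in Theorem \ref{th:surf}. Each cusp is identified with a region $\{y>y_0\}$ of the half-plane $\{z=x+iy\}$, modulo $z\mapsto z+1$. We let $\chi_j(y)$ be a cutoff supported in the $j$-th cusp and equal to $1$ for large $y$. In the funnels, $\rho$ denotes the usual boundary defining function.

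For $g\in C_c^\infty(M)$, the family $R_\Delta(s)g$ lies in $\rho^sC^\infty$ in the funnels and has the form $a(s)y^{1-s}+O(y^{-\infty})$ in the cusps. Both statements hold meromorphically in $s$; see \cite{GuZw} and \cite[Chapter 6]{Bo}.

\subsection{Half-integers}
\begin{proof}[Proof of Theorem \ref{th:surf}, part 1)]
Here $s_0=\demi-k$ and $\mu<0$. So in the definition of $\mc Q(s_0)$ the family $g$ is arbitrary, and $v=R_\Delta(1-s_0)g(s_0)$. Under $\PP$, the operator $-X-\la_0$ becomes multiplication by $\eps$. This maps $\mc Q(s_0)$ onto the space of polar parts of the $R_\Delta(s)g(s)$, which has dimension $\dim\Res_\Delta(s_0)$. Its kernel corresponds to the resonant states. Their pushforwards are the functions
\[
f=R_\Delta(s)g(s)\big|_{s=s_0}-R_\Delta(1-s_0)g(s_0),
\]
where $g$ is such that $R_\Delta(s)g(s)$ is holomorphic. It remains to identify these functions.

They solve $(\Delta-\mu)f=0$, and in a funnel $f\in\rho^{1/2-k}C^\infty$. The absence of a term $\rho^{1/2+k}\log\rho$ means that the leading coefficient is killed by the scattering operator at $\demi+k$. This is a differential operator on the boundary circle that depends only on the funnel, and it is injective \cite[Section 4.3]{GHW}. So the leading coefficient vanishes, and then $f=O(\rho^{1/2+k})$ by the indicial equation. In the $j$-th cusp, $f=a_jy^{1/2+k}+O(1)$. Thus $f-\sum a_jE_j(k+\demi)$ is an $L^2$ eigenfunction with negative eigenvalue, and it vanishes.

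Conversely, take $g(s)=(\Delta-s(1-s))(\chi_jy^{1-s})$. Then $R_\Delta(s)g(s)=\chi_jy^{1-s}$ for $\re s>1$, hence for all $s$. The resulting function $f$ is $E_j(k+\demi)$.
\end{proof}

\subsection{Resonant states at negative integers}
From now on $\la_0=-\ell$ and $s_0=1-\ell$. In the half-plane model, \eqref{poisson} reads $u=P(z,\xi)^\la\omega(\xi)$ with $P=y/|z-\xi|^2$. Here $\omega$ acts on the functions $\phi$ such that $(1+\xi^2)^s\phi$ is smooth on $\rr\cup\{\infty\}$.

A $1$-periodic distribution $\omega_0$ on $\rr$ defines such a functional $[\omega_0]_s$ for $\re s>\demi$. This family continues meromorphically with poles only in $\demi-\nn_0$. Indeed, the part of $\omega_0$ with mean zero is handled by integration by parts, and the constant part is a multiple of $|t|^{2s-2}$ in the coordinate $t=1/\xi$. We say that $\omega$ is \emph{regular} at a cusp, placed at $\infty$, if $\omega=[\omega|_\rr]_{s_0}$.

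\begin{lemm}\label{char}
Let $u\in\mc D'(SM)$ satisfy $U_-u=(X-\ell)u=0$, and let $\omega$ be given by \eqref{poisson}. Then $u\in\Res_X(-\ell)$ if and only if $\supp\omega\subset\Lambda$ and $\omega$ is regular at every cusp.
\end{lemm}
\begin{proof}
\textbf{Necessity.} Let $u=\Pi f$, so that $R_X(\la)f\equiv-u/\eps$. If the backward endpoints of a compact subset of $S\hh$ avoid $\Lambda$, its backward trajectories leave $\supp f$ for good after a bounded time. So $R_X(\la)f$ is entire there, and $\supp\omega\subset\Lambda$.

At a cusp, $\omega-[\omega|_\rr]_{s_0}$ is supported at $\infty$ and invariant under $\xi\mapsto\xi+1$. Translations act unipotently on distributions supported at $\infty$, so it is invariant under all of them. It therefore suffices to show that the average $\bar u$ of $u$ over $x\in[0,1]$ is the state associated with $c_0[1]_{s_0}$, where $c_0$ is the mean of $\omega|_\rr$.

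Translation invariant functions on $G$ are even functions of the bottom row $(\alpha,\beta)$ of the matrix. In these coordinates
\[
y=(\alpha^2+\beta^2)^{-1},\qquad P=\beta^2,\qquad X=\demi(\alpha\pl_\alpha-\beta\pl_\beta),\qquad U_-=\beta\pl_\alpha .
\]
The state associated with $[1]_s$ is the meromorphic family of distributions $|\beta|^{2\la}$, which is holomorphic at $\la_0$. Let $w_\la$ be the average of $R_X(\la)f$, on a punctured disc $\{y>y_1\}$ over which $f=0$. For $\re\la>0$ it is a bounded solution of $(X+\la)w_\la=0$, so
\begin{equation}\label{zeromode}
w_\la=|\beta|^{2\la}h_\la(\alpha\beta).
\end{equation}

Restricting to $\beta\neq0$, we see that $h_\la$ continues meromorphically as a distribution of one variable. There, $U_-^jw_\la=|\beta|^{2\la+2j}h_\la^{(j)}(\alpha\beta)$. By \eqref{shift}, this is bounded and holomorphic for $\re\la>-j$. So $h_\la$ is meromorphic with values in $C^\infty$, and \eqref{zeromode} persists on the whole punctured disc for all $\la$. On $\beta\neq0$ we have $\bar u=c_0|\beta|^{2\la_0}$, whence $h_\la\equiv-c_0/\eps$. Then \eqref{zeromode} gives $\bar u=c_0|\beta|^{2\la_0}$ across $\beta=0$ as well.

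\textbf{Sufficiency.} In the $j$-th cusp, let $u^j_\la$ be the state associated with $[\omega|_\rr]_s$. By regularity, $u^j_{\la_0}=u$ there. Let $M_R$ be the open $R$-neighborhood of the convex core. Let $\theta\in C^\infty(M)$ equal $1$ on $M_R$ and be supported in $M_{R+1}$. With $\chi=\theta(1-\sum_j\chi_j)\in C_c^\infty(M)$, set
\[
u_\la=\chi u+\sum_j\chi_ju^j_\la,\qquad f_\la=\chi u+\sum_j(X\chi_j)\,\frac{u^j_\la-u}{\eps}.
\]
Then $(X+\la)u_\la=\eps f_\la+(X\theta)u$. The family $f_\la$ is compactly supported, meromorphic on $\cc$ and holomorphic at $\la_0$. It is a finite sum of distributions of the type allowed in Remark \ref{rough}.

Let $h\in C_c^\infty(SM)$ be supported over $M_R$. Along a trajectory whose backward endpoint is in $\Lambda$, the distance to the convex core is convex and bounded in the past, hence non-decreasing. So $\cjg(X\theta)u,h\circ\varphi_t\cjd=0$ for $t\geq0$, and
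\begin{equation}\label{duhamel}
\cjg u_\la,h\cjd=\eps\int_0^Te^{-\la t}\cjg f_\la,h\circ\varphi_t\cjd\,dt+e^{-\la T}\cjg u_\la,h\circ\varphi_T\cjd .
\end{equation}

For $\re s>1$ we have $|\cjg u_\la,h'\cjd|\leq C_\la\|h'\|_{C^r}$ for all $h'\in C_c^\infty(SM)$. Here the norm is defined by left invariant fields, and $r$ does not depend on $\la$. Indeed, up to a constant, the contribution of a cusp is
\[
\int_0^1\!\!\int_{y_0}^\infty\chi_j\,\big\cjg\omega|_\rr,P(z,\cdot)^sh'(z,\cdot)\big\cjd\,\frac{dy\,dx}{y^2}.
\]
In this formula $\omega|_\rr$ is periodic of finite order, $\pl_\xi$ is $\pm2P$ times the angular derivative in the fiber, and $\int_\rr P^\sigma d\xi=C_\sigma y^{1-\sigma}$. This gives the bound.

Since $\|h\circ\varphi_T\|_{C^r}=O(e^{rT})$, we may let $T\to\infty$ in \eqref{duhamel} when $\re\la$ is large. We get $u_\la=-\eps R_X(\la)f_\la$ over $M_R$, and this continues to $\la_0$. By Remark \ref{rough}, $u$ agrees over $M_R$ with an element of $\Res_X(\la_0)$. As $R$ is arbitrary and this space is finite dimensional, $u\in\Res_X(\la_0)$.
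\end{proof}

Write $u=\sum u_k$ for the Fourier series in the fibers, so that $u_k$ is a section of the $k$-th power $\mc K^k$ of the canonical bundle. The functions $P(z,\cdot)^{s_0}$ span the polynomials of degree at most $2\ell-2$. So $u_0=0$ if and only if $\omega$ annihilates these polynomials. In that case we set, as in \cite[Section 4]{GHW},
\[
F(z)=\frac1{2\pi i}\Big\cjg\omega,\frac1{\xi-z}\Big\cjd=\frac1{2\pi i}\Big\cjg\omega,\frac1{\xi-z}\Big(\frac{\xi-\bar z}{z-\bar z}\Big)^{2\ell-1}\Big\cjd,\qquad z\notin\rr .
\]
The second expression shows that $u_\ell$ and $u_{-\ell}$ are fixed non-zero multiples of $F(z)dz^\ell$ and $F(\bar z)d\bar z^\ell$.

In the disc model, this construction splits a Fourier series $\sum_{|k|\geq\ell}\omega_ke^{ik\alpha}$ into its two halves. Hence $\omega\mapsto F\,dz^\ell$ is an equivariant bijection onto the $\ell$-differentials that are holomorphic off the circle and grow at most polynomially near it. The distribution $\omega$ is the jump of $F$, so $\supp\omega\subset\Lambda$ exactly when $F\,dz^\ell$ extends holomorphically to $\overline\cc\setminus\Lambda$.

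\begin{lemm}\label{holom}
The resonant states in $\Res^0_X(-\ell)$ satisfy $u_0=0$, and $u\mapsto F\,dz^\ell$ maps them bijectively onto $H_\ell(M)$. The dimension of $H_\ell(M)$ is as stated in Theorem \ref{th:surf}.
\end{lemm}
\begin{proof}
Let $\omega_0=\sum c_ke^{2\pi ik\xi}$. We evaluate $[\omega_0]_{s_0}$ on $\phi$ by continuing $\cjg\omega_0,(1+\xi^2)^{-\eps}\phi\cjd$ to $\eps=0$. If $\phi$ is a polynomial, the modes $k\neq0$ contribute $0$ by integration by parts. The constant mode gives beta integrals containing the factor $1/\Gamma(\eps)$, so it also contributes $0$. For $\phi=(\xi-z)^{-1}$ we find
\[
F(z)=\pm\Big(\frac{c_0}2+\sum_{\pm k>0}c_ke^{2\pi ikz}\Big),\qquad\pm{\rm Im}\,z>0 ,
\]
which satisfies \eqref{match}. By Lemma \ref{char}, every resonant state in the first band thus has $u_0=0$ and gives an element of $H_\ell(M)$.

Conversely, let $F\,dz^\ell\in H_\ell(M)$. Its hyperbolic norm on each half-plane is bounded in the funnels and is $O(y^\ell)$ in the cusps. So it has polynomial growth, and it comes from an invariant $\omega$ supported in $\Lambda$. At a cusp, the transform of $\omega-[\omega|_\rr]_{s_0}$ has no jump across $\rr$. It is therefore entire and periodic, with finite and opposite limits at $\pm i\infty$, so it vanishes. Hence $\omega$ is regular, and Lemma \ref{char} applies.

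To compute the dimension, compactify $\Gamma\backslash(\overline\cc\setminus\Lambda)$ by adding the divisor $D$ of its $2n_c$ punctures. The resulting curve has $e=1$ component if $M$ has a funnel, and $e=2$ components otherwise. On it, $\deg\mc K(D)=2|\chi(M)|>0$. The differentials with finite limits at the cusps are the holomorphic sections of $\mc K(D)^\ell$.

For $\ell\geq2$, the Riemann--Roch theorem shows that these sections form a space of dimension $(2\ell-1)|\chi(M)|+n_c$, and that their values on $D$ are arbitrary. So \eqref{match} imposes $n_c$ independent conditions. For $\ell=1$, \eqref{match} says that the two punctures of each cusp carry the same residue. The residue theorem leaves $n_c-1$ free residues, and the holomorphic $1$-forms add $|\chi(M)|-n_c+e$ dimensions. The total is $|\chi(M)|+e-1$.
\end{proof}

\subsection{Jordan blocks at negative integers}
By the mean ergodic theorem, $\Pi_0$ is the projector onto the flow invariant functions in $L^2(SM)$. These are constant by the Howe--Moore theorem, so
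\begin{equation}\label{Pi0}
\Pi_0U_-=0,\qquad U_+\Pi_0=0 .
\end{equation}
Let $\eta_\pm$ be the operators that raise and lower the Fourier modes. By \cite[Lemma 2.2]{GHW}, the equations $U_-u=0$ and $(X-\ell)u=v$ imply
\begin{equation}\label{rec}
2\eta_\pm u_{k\mp1}=(\ell\mp k)u_k+v_k .
\end{equation}
In particular, a resonant state in the first band with $u_\ell=u_{-\ell}=0$ vanishes.

\begin{proof}[Proof of Theorem \ref{th:surf}, part 2)]
\textbf{The kernel.} As $s_0\neq\demi$, the maps $\push$ and $\PP$ have the same kernel on $\Res^0_X(-\ell)$. This kernel is $X$-invariant, and it contains the resonant states by Lemma \ref{holom}. If it were larger, it would contain some $u$ such that $v=(X-\ell)u$ is a non-zero resonant state. We argue as in \cite[Proposition 2.4]{GHW}. From $u_0=v_0=0$ and \eqref{rec} we get $u_k=v_k=0$ for $|k|<\ell$. Then \eqref{rec} with $k=\pm\ell$ gives $v_{\pm\ell}=0$. Hence $v=0$, a contradiction.

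\textbf{The image.} If $u\in\mc B$ were not in the first band, \eqref{HC} would give $U_-^{2\ell-1}u\neq0$, as in Lemma \ref{link}. This is excluded by \eqref{shift} for $\ell\geq2$, and by \eqref{shift} and \eqref{Pi0} for $\ell=1$. So $\mc B=\Res^0_X(-\ell)$. By the remark after \eqref{rec}, Lemma \ref{dual} applies to the space $\mc T$ of test functions having only the modes $\pm\ell$.

Let $\Theta(x,x')$ evaluate a section of $\mc K^{\pm\ell}$ at $x'$ on the unit vector pointing to $x$. On such sections, the kernel of $-\push R_X(\la)$ is the sum over $\Gamma$ of $\Theta e^{-\la d}/\sinh d$. Since $\eta_\pm^2\cosh d=0$, the corresponding kernel for $R_\Delta(s)\eta_\mp^\ell$ is, off the diagonal, a constant multiple of
\[
\Theta\,\sinh^\ell d\,\Big(\frac{\pl}{\pl\cosh d}\Big)^\ell G_s=\Theta\,\frac{(-1)^\ell\,\Gamma(s+\ell)}{2\sqrt\pi\,\Gamma(s+\demi)}\,e^{-sd}\big(1+O(e^{-2d})\big).
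\]
The last factor is a power series in $e^{-2d}$. The residue of $G_s$ at $s=-i$ is a polynomial of degree $i$ in $\cosh d$, which $\eta_\pm^\ell$ kills if $i<\ell$. So this kernel is holomorphic, as a distribution, at all the points $s_0+2j$, $j\geq0$. Its leading coefficient does not vanish there.

As in \eqref{expansion}, we obtain $\push R_X(\la)\equiv\sum_jb_j(s)R_\Delta(s+2j)\eta_\mp^\ell$ on these sections, with $b_j$ holomorphic and $b_0(s_0)\neq0$. Only $j=0$ contributes to the generalized $\mu$-eigenspace. Writing $\Pi^\Delta=\res_{s_0}R_\Delta$, we conclude from Lemma \ref{dual} that
\[
\push\Res^0_X(-\ell)=\cc[\Delta]\,\Pi^\Delta\big(\eta_-^\ell C_c^\infty(M;\mc K^\ell)+\eta_+^\ell C_c^\infty(M;\mc K^{-\ell})\big).
\]

Suppose that this is a proper subspace of $\Res_\Delta(s_0)$. Choose $g\in C_c^\infty(M)$ annihilating it but not $\Res_\Delta(s_0)$. As $\Pi^\Delta$ is symmetric, $\Pi^\Delta g\neq0$ and $\eta_\pm^\ell\Delta^j\Pi^\Delta g=0$ for all $j$. So there is a non-zero $f\in\Res_\Delta(s_0)$ with
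\[
(\Delta-\mu)f=0,\qquad\eta_+^\ell f=\eta_-^\ell f=0 .
\]
A solution of these equations on $\hh$ is determined by the values $\eta_\pm^jf(o)$, $j<\ell$. The solutions thus form a finite dimensional representation of $G$. Since $\Gamma$ is Zariski dense, $f$ is constant. On the other hand, $f$ is the residue of a family $R_\Delta(s)g(s)$ with a simple pole, so $f=ay^\ell+O(y^{-\infty})$ in a cusp. Hence $f=0$, a contradiction. Together with Lemma \ref{holom}, this completes the proof.
\end{proof}

\subsection{The other bands}
\begin{proof}[Proof of Proposition \ref{bands}]
We follow \cite[Section 3]{GHW}. Since $U_\pm R_X(\la)=R_X(\la\mp1)U_\pm$, the field $U_\pm$ maps $\Res_X(\la_0)$ into $\Res_X(\la_0\mp1)$. On $\Res^0_X(\la_0+j)$, the relation $[U_+,U_-]=2X$ gives
\[
U_-^{j+1}U_+^j=0,\qquad U_-^jU_+^j=j!\prod_{i=0}^{j-1}(-2X-i).
\]
There are no resonances in $\re\la>0$, so the last operator is invertible unless $\la_0+j=0$.

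Let $u\in\Res_X(\la_0)$ satisfy $U_-^{j+1}u=0$ and $U_-^ju\neq0$, with $j\geq1$. Then $\la_0+j\neq0$ by \eqref{Pi0}. So there is a unique $v\in\Res^0_X(\la_0+j)$ with $U_-^j(u-U_+^jv)=0$. Induction on $j$ gives the decomposition. A summand with $j\geq1$ and $\la_0+j=0$ vanishes by \eqref{Pi0}.
\end{proof}

\section{Zeta functions}

Let $M$ be a non-elementary geometrically finite surface of infinite area, and put $m(s_0)=\dim\Res_\Delta(s_0)$ for $s_0\neq\demi$. By Borthwick, Judge and Perry \cite{BJP}, the order of the Selberg zeta function $Z_S$ at $s_0\neq\demi$ is $m(s_0)+(2\ell-1)|\chi(M)|$ if $s_0=1-\ell$ with $\ell\in\nn$. It is $m(s_0)-n_c$ if $s_0\in\demi-\nn$, and $m(s_0)$ at all other points. Comparing with Theorems \ref{th:main} and \ref{th:surf} gives the following.

\begin{corr}
If $n_c\geq1$, then
\[
\dim\Res^0_X(s_0-1)=\begin{cases}{\rm ord}_{s_0}Z_S&\textrm{if }s_0\notin\demi-\nn_0,\\ {\rm ord}_{s_0}Z_S+2n_c&\textrm{if }s_0\in\demi-\nn .\end{cases}
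\]
\end{corr}

Thus the equality between first band multiplicities and orders of $Z_S$, which holds everywhere for convex co-compact surfaces \cite{GHW}, fails at the negative half-integers as soon as there is a cusp.

\end{document}
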